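\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Zm}{\mathbb{Z}/m\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\km}{k_{\mathrm{mix}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\title[Mixing and Cutoff]{Mixing and Cutoff on the Uni-Uppertriangular Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Simple random walk on the Heisenberg group mod $m$ mixes in order $m^2$ steps. We prove that its $n\times n$ version mixes in order $m^2n\log n+n^2\log m$ steps, with constants independent of both $n$ and $m$. We also prove that the walk has a total variation cutoff as $n\to\infty$, for every fixed modulus and for all $m\ge C\sqrt n$. The case $m=2$ answers a question of Ganguly and Martinelli.
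\end{abstract}
\maketitle

\section{Introduction}\label{S1}
For $n\ge3$ and $m\ge2$, write $G=U_n(m)$ for the group of $n\times n$ upper triangular matrices over $\Zm$ with unit diagonal. Thus $U_3(m)$ is the Heisenberg group. Left multiplication by
$$x_i(a)=I+aE_{i,i+1},\qquad 1\le i\le n-1,$$
adds $a$ times row $i+1$ to row $i$. Let $Q$ be the law of $x_i(a)$, where $i$ is uniform and $a$ is an independent \emph{coin}. The coin may be \emph{simple} ($\pm1$ with probability $\frac12$ each, in which case $m$ is taken odd) or \emph{lazy} ($-1,0,1$ with probabilities $\frac14,\frac12,\frac14$). The theorems cover both. With $U$ the uniform distribution, put
$$d(k)=\|Q^{*k}-U\|_{TV},\qquad \km(\delta)=\min\{k:d(k)\le\delta\}.$$

Bump, Diaconis, Hicks, Miclo and Widom \cite{BDHMW} gave a Fourier proof that $\km$ has order $m^2$ when $n=3$. The first result here finds the order in every dimension.

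\begin{theorem}\label{T1}
There are universal constants $c,C>0$ such that, for all $n$ and $m$,
$$c\,(m^2n\log n+n^2\log m)\le \km(1/4)\le C\,(m^2n\log n+n^2\log m).$$
\end{theorem}

The second shows that convergence is abrupt.

\begin{theorem}\label{T2}
Let $n\to\infty$. Then $\km(\delta)/\km(1-\delta)\to1$ for every $\delta\in(0,1)$, in each of the following cases.
\begin{enumerate}[(a)]
\item The modulus $m$ is fixed.
\item $m=m(n)\ge C\sqrt n$, with $C$ universal. In this case
$$\km(\delta)\sim\frac{n\log n}{2\gamma},\qquad \gamma=1-\E\cos\frac{2\pi a}{m}.$$
\end{enumerate}
\end{theorem}

Theorems \ref{T1} and \ref{T2}(b) rest on a comparison with the abelianization. Let $\bar d(k)$ be the distance to uniformity of the superdiagonal after $k$ steps.

\begin{theorem}\label{T3}
There are universal $c,C>0$ such that, for $k\ge Cn(n+m)\log m$,
$$0\le d(k)-\bar d(k)\le e^{-ck/(nm)}.$$
\end{theorem}

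Section \ref{S2} describes earlier work and what remains open. Section \ref{S3} proves Theorems \ref{T1}, \ref{T2}(b) and \ref{T3} from one eigenvalue bound. Section \ref{S4} derives Theorem \ref{T2}(a), the hardest part, from four further estimates. These five results are proved in Sections \ref{S5} and \ref{S6}.

\section{Background and References}\label{S2}
Standard facts about mixing times may be found in \cite{LPW}.

\subsection{Random Walk on $U_n(m)$}
For fixed $n$, Diaconis and Saloff-Coste \cite{DSC} showed that the mixing time has order $m^2$ and that there is no cutoff. Diaconis and Hough \cite{DH} found the rates for single entries. For growing $n$, Stong \cite{Stong} found the order of the spectral gap, and Peres and Sly \cite{PS} proved that order $n^2$ steps suffice when $m=2$. The best general bound has been that of Nestoridi and Sly \cite{NS},
$$\km(1/4)=O\big(m^2n\log n+n^2e^{C\sqrt{\log m}}\big)$$
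for prime $m$, with $(\log m)^{2/3}$ in the exponent for composite $m$. Theorem \ref{T1} replaces the exponential by $\log m$, which is optimal. The term $n^2\log m$ is already visible in the diameter \cite{ET}, so the new part is the upper bound.

For $m=2$ a column of the matrix is an East process, whose cutoff was proved in \cite{GLM}. Ganguly and Martinelli \cite{GM} extended this to a bounded or slowly growing number of columns and asked whether the whole matrix has a cutoff. Theorem \ref{T2}(a) says that it does. Hermon, Huang and Salez \cite{HHS} reduce mixing and cutoff on a general nilpotent group to its abelianization. For $U_n(m)$ their hypothesis requires $m$ to be exponentially large in $n$. Theorem \ref{T2}(b) needs only $m\ge C\sqrt n$. By Theorem \ref{T1}, the abelianization mixes strictly faster once $m=o(\sqrt n)$.

\subsection{Sources of the Methods}
The observation that one row is linear in its own coins is from \cite{PS}, and the resulting conditional Fourier bound is from \cite{NS}. Proposition \ref{P1} is a path argument in the spirit of \cite{BDHMW}. Its first case concerns Harper's operator, for which bounds of this order are known \cite{BZ}.

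The action of $G$ on additive characters is the basis of the supercharacter theory of Andr\'e and Yan; see \cite{ADS}. Splitting characters by rank, and bounding the low ranks through row and column restrictions, was suggested by the level inequalities of Ellis, Evra, Kindler and Lifshitz; see \cite{EKL}. Proposition \ref{P2} adapts the argument of Aizenman and Wehr \cite{AW}, which plays a boundary bound against a central limit theorem. Lemma \ref{L1} is a form of Odlyzko's lemma \cite{Odl}. Finishing a cutoff proof with the spectral gap, once the density is controlled, follows Salez \cite{Salez}.

\subsection{Open Problems}
We expect a cutoff along every sequence with $n\to\infty$. We do not prove this when $m\to\infty$ with $m<C\sqrt n$. In Theorem \ref{T2}(a) the cutoff occurs at a time of order $n^2$, but the proof does not show that $\km/n^2$ converges.

\section{Fourier Analysis}\label{S3}
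Constants in this section are universal. Write $N=n-1$ and $t=k/N$.

\subsection{Basic Formulas}
For $z\in\Zm$ let $e(z)=e^{2\pi iz/m}$ and $\varphi(z)=\E\,e(az)$. Let $|z|$ be the distance from $z/m$ to the nearest integer. For the lazy coin, $\varphi(z)=\cos^2(\pi z/m)$ and $1-\varphi(z)^2\ge4|z|^2$. For the simple coin, $\varphi(z)=\cos(2\pi z/m)$ and $1-\varphi(z)^2\ge4|2z|^2$.

For $s\ge2$ and $\xi\ne0$ let $\Omega=\{z\in(\Zm)^s:z_s=\xi\}$, with counting measure. Let $T_j$ be the permutation of $\Omega$ which adds $z_{j+1}$ to $z_j$. The following bound is proved in Section \ref{S6.1}. Its point is that $c$ does not depend on $s$.

\begin{proposition}\label{P1}
Every real function $f$ on $\Omega$ satisfies
$$\sum_{j=1}^{s-1}\|f\circ T_j-f\|^2+\sum_z|z_1|^2f(z)^2\ \ge\ c\,|\xi|^{2/s}\|f\|^2.$$
\end{proposition}

Define an operator on $\ell^2(\Omega)$ by
$$\mathcal Mf(z)=f(z)-\frac1N\Big(\sum_{j<s}\big(f(z)-\E f(T_j^az)\big)+\big(1-\varphi(z_1)^2\big)f(z)\Big).$$
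For $s\le N$ it is symmetric with nonnegative entries, so its norm is its top eigenvalue. Proposition \ref{P1}, after the substitution $z\mapsto2z$ for the simple coin, gives
\begin{equation}\label{norm}
\|\mathcal M\|\le 1-c\,m^{-2/s}/N.
\end{equation}

\subsection{Proof of Theorem \ref{T3}}
The lower bound holds by projection. Let $X_l=x_{i_l}(a_l)X_{l-1}$ be the walk, with $X_0=I$. Let $\mu_i$ be the law of $X_k$ after the entries beyond the superdiagonal in rows $1,\dots,i$ are replaced by independent uniform variables. Then $\mu_0=Q^{*k}$ and $\|\mu_{n-2}-U\|_{TV}=\bar d(k)$.

To compare $\mu_{i-1}$ with $\mu_i$, condition on all the $i_l$ and on the coins with $i_l\ne i$. This fixes the history of the rows below $i$ and the superdiagonal entries above row $i$. For $y$ supported on $(i,n]$,
$$(X_ky)_i=\sum_{l:\,i_l=i}a_l\,(X_{l-1}y)_{i+1}.$$
Cauchy--Schwarz and the Plancherel theorem on $(\Zm)^{n-i}$ now give
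$$4\|\mu_{i-1}-\mu_i\|_{TV}^2\le\sum_y\E\prod_{l:\,i_l=i}\varphi\big((X_{l-1}y)_{i+1}\big)^2,$$
where $y$ runs over the vectors whose last nonzero coordinate has index $i+s$ with $s\ge2$. Fix $s$ and the value $\xi$ of this coordinate. By the Markov property the corresponding terms sum to $\langle1,\mathcal M^k1\rangle\le m^{s-1}\|\mathcal M\|^k$. So by \eqref{norm} the right side is at most
$$\sum_{s=2}^{N}m^s\exp(-c\,t\,m^{-2/s}).$$

Bernoulli's inequality gives $sm^{2/s}\le s+2m$. Hence, if $t\ge C(n+m)\log m$, each term is at most $e^{-ct/(2m)}$. Summing over $i$ gives $d(k)-\bar d(k)\le n^{3/2}e^{-ct/(4m)}$. The factor $n^{3/2}$ is absorbed for large $C$, because $\log n\le2(1+n/m)\log m\le 2t/(Cm)$. \qed

\subsection{Proof of Theorems \ref{T1} and \ref{T2}(b)}\label{S3.3}
The superdiagonal walk has eigenvalues $\beta_z=N^{-1}\sum_i\varphi(z_i)$, for $z\in(\Zm)^N$. Note that $\gamma=1-\varphi(1)$ has order $m^{-2}$. Use $\beta^{2k}\le e^{-2k(1-\beta)}+e^{-2k(1+\beta)}$ and factor the sums. For $t\ge m^2$ this gives
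\begin{equation}\label{ab}
4\bar d(k)^2\le\sum_{z\ne0}\beta_z^{2k}\le\big(1+Ce^{-2\gamma t}\big)^N-1+\big(Ce^{-ct/m^2}\big)^N.
\end{equation}
With Theorem \ref{T3} this proves the upper bound of Theorem \ref{T1}. It also proves the upper bound of Theorem \ref{T2}(b). Indeed, if $m\ge C\sqrt n$ with $C$ large, then $k\ge n\log n/(2\gamma)$ is in the range of Theorem \ref{T3} for large $n$.

For lower bounds, take a Poisson number of steps with mean $Nu$. The superdiagonal entries are then independent. So $\sum_i\cos(2\pi X_{i,i+1}/m)$ has mean $Ne^{-\gamma u}$ and variance at most $N$. Under $U$ it has mean $0$ and variance at most $N$. Chebyshev's inequality gives
$$\bar d(k)\ge1-8e^{2\gamma u}/N-\PP\{\mathrm{Poisson}(Nu)<k\}.$$
Therefore $\km(\delta)\ge(1-o(1))\,n\log n/(2\gamma)$, uniformly in $m$. This finishes Theorem \ref{T2}(b).

Next, $x_i$ and $x_j$ commute when $|i-j|\ge2$. So any word can be rearranged to satisfy $i_{l+1}\ge i_l-1$, which makes $i_l+2l$ strictly increasing. The support of $Q^{*k}$ thus has at most $2^{2k+n}3^k$ elements, and for large $n$
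\begin{equation}\label{count}
\km(\delta)\ge\tfrac1{10}n^2\log m.
\end{equation}
For bounded $n$, the inequality $\bar d(k)\ge\frac12(1-\gamma/N)^k$ gives $\km(1/4)\ge cm^2$. This finishes Theorem \ref{T1}. \qed

\medskip
Any nontrivial eigenvalue $\beta$ of $Q$ satisfies $|\beta|^k\le2d(k)$. Letting $k\to\infty$ in Theorem \ref{T3} and \eqref{ab} recovers a bound of Stong's type:
\begin{equation}\label{gap}
|\beta|\le e^{-c/(nm^2)}.
\end{equation}

\begin{remark}
For $n=3$ and the simple coin, $\max_{z\neq0}|\beta_z|=\cos(\pi/m)$. Theorem \ref{T3} and \eqref{ab} then give $\frac12\cos^k(\pi/m)\le d(k)\le C\cos^k(\pi/m)$ for all $k$ and all large odd $m$. So the constant $2\pi^2$ in the exponent of \cite[Theorem 1]{BDHMW} should be $\pi^2/2$, to leading order.
\end{remark}

\section{Cutoff for a Fixed Modulus}\label{S4}
From now on, except in Section \ref{S6.1}, $m$ is fixed, constants may depend on $m$, and $n$ is large. Densities and $L^p$ norms on a group refer to its uniform distribution.

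The proof has two parts. Once the walk is not almost singular, its density is typically $e^{o(n^2)}$. A density of this size can then be reduced to $e^{o(n)}$ in $o(n^2)$ further steps, after which \eqref{gap} applies.

\subsection{Four Estimates}\label{S4.1}
Give each $i\in\mathbb Z$ a rate one Poisson clock, and give each ring an independent lazy coin $a$. For an interval $J$ of indices and an interval of time, the \emph{product on $J$} is the product of the $x_i(a)$ over the rings with $i,i+1\in J$, later rings on the left. It is a principal submatrix of the product on any larger $J$. Let $P_t$ be the law of the product on $[1,n]$ over a time interval of length $t$, and let $f_t$ be its density.

\begin{proposition}\label{P2}
Suppose $t=O(n)$ and $\|P_t-U\|_{TV}$ stays bounded away from $1$. Then $P_t\{f_t>e^{\eta n^2}\}\to0$ for every fixed $\eta>0$.
\end{proposition}

Write $\Ent$ for Shannon entropy and $U_H$ for the uniform law on a subgroup $H$. The next estimate says that a measure whose entropy grows slowly is nearly invariant under block diagonal subgroups.

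\begin{proposition}\label{P3}
Let $\log^2n\le x_0\le\ell\le n$. Let $H$ be the block diagonal subgroup for a partition of $[1,n]$ into $L$ intervals of length at most $\ell$. If $\Ent(P_x*\mu)\le\Ent(\mu)+\theta x$ for all $x\ge0$, then
$$\Ent(U_H*\mu)-\Ent(\mu)\le C\big(\ell\theta\log^2(2\ell/x_0)+x_0\min(n,\ell\theta)+L\big).$$
\end{proposition}

By inversion, the same holds with all convolutions on the right.

For the other two estimates, let $\epsilon_*$ be a small constant and put
\begin{equation}\label{par}
n^{-1/19}\le\epsilon\le\epsilon_*,\qquad D=\epsilon^{20}n^2,\qquad \ell=\lceil\epsilon^5n\rceil,\qquad r=\lceil\epsilon^{16}n\rceil.
\end{equation}
Note that $\ell r$ has order $\epsilon D$. Cut $[1,n]$ into consecutive blocks $B_1,\dots,B_L$ of length $\ell$, except that $B_1$ may be shorter. Set $B_0=B_{L+1}=\emptyset$. Let $H_0$ be the block diagonal subgroup. For $0\le b\le L$ let $G_b$ be the uni-uppertriangular group on $B_b\cup B_{b+1}$. Put
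$$H_1=\prod_{b\text{ odd}}G_b,\qquad H_2=\prod_{b\text{ even}}G_b.$$
Both contain $H_0$. On $L^2(G)$, let $R_j$ average over right multiplication by $H_j$, and let $\mathcal L$ average over left multiplication by $H_0$.

For $M$ strictly upper triangular over $\Zm$, the functions
$$\chi_M(X)=e\Big(\sum_{i<j}M_{ij}X_{ij}\Big)$$
form an orthonormal basis of $L^2(G)$. Call row $i$ of $M$ \emph{new} if $(M_{ij})_{j>i}$ is not a linear combination of the vectors $(M_{i'j})_{j>i}$ with $i'<i$. The \emph{level} of $M$ is the number of new rows. Let $\Pi$ be the projection on the span of the $\chi_M$ of level at least $r$, and put
$$K(X)=\sum_{\operatorname{level}(M)<r}|\mathcal LR_0\chi_M(X)|^2.$$

\begin{proposition}\label{P4}
$\|R_2R_1\Pi\|\le e^{-c\epsilon D}$.
\end{proposition}

\begin{proposition}\label{P5}
Let $J^+=(2\ell,n+\ell]$ and $J^-=(-\ell,n-2\ell]$. There are sets $\mathcal B^\pm$ of uni-uppertriangular matrices on $J^\pm$, each of uniform measure at most $e^{-2D}$, with the following property. The products $X,X^+,X^-$ on $[1,n],J^+,J^-$ over any one time interval satisfy
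$$\PP\{X^+\notin\mathcal B^+,\ X^-\notin\mathcal B^-,\ K(X)>e^{C\epsilon D}\}\le\epsilon.$$
\end{proposition}

\subsection{Reducing the Density}
Let $\mathcal E_s(t,D)$ be the event that $f_t\le e^D$ at the product on $(s,s+n]$ over $[-t/2,t/2]$.

\begin{proposition}\label{P6}
Assume \eqref{par}. Let $\mathcal E^*$ be the event that $\mathcal E_s(t,D)$ holds for $s=0$, for some $s\in[\ell,2\ell]$, and for some $s\in[-2\ell,-\ell]$. Then
$$\PP\big(\mathcal E^*\setminus\mathcal E_0(t+2\epsilon n,\,2^{-20}D)\big)\le3\epsilon.$$
\end{proposition}

\begin{proof}
Write $\mathcal E_0=\mathcal E_0(t,D)$. We may assume $\PP(\mathcal E_0)\ge\epsilon$. Let $\nu$ be $P_t$ conditioned on $\{f_t\le e^D\}$. Then $\Ent(\nu)\ge\log|G|-2D$. Put $\theta=2D/(\epsilon n)$ and choose $u,v\ge0$ to maximize
$$\Ent(P_u*\nu*P_v)-\theta(u+v).$$
Then $u+v\le\epsilon n$, and $\mu=P_u*\nu*P_v$ satisfies the hypothesis of Proposition \ref{P3} on both sides. Also $\mu$ is the law, given $\mathcal E_0$, of the product $X$ on $[1,n]$ over $[-t/2-v,t/2+u]$.

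Apply Proposition \ref{P3} with $2\ell$ in place of $\ell$ and $x_0=\max(\epsilon^{24}n,\log^2n)$. Here $\ell\theta\le4\epsilon^4D$ and $L+1\le\epsilon^4D$. Either $x_0n=\epsilon^4D$, or else $x_0=\log^2n\le C\log^2(1/\epsilon)$. So each of $\mathcal L,R_1,R_2$ raises the entropy of $\mu$ by at most $C\epsilon^4\log^2(1/\epsilon)D\le\epsilon^3D$.

Let $D'=2^{-21}D$. Let $A$ be the set where $\mu/U>e^{D'}$ and $K\le e^{C\epsilon D}$, with $C$ from Proposition \ref{P5}. We claim $\mu(A)<\epsilon$. Suppose not, and let $f$ be the density of $\mu$ conditioned on $A$. The entropy of a mixture of two laws exceeds the average of their entropies by an amount in $[0,\log2]$. So each of $\mathcal L,R_1,R_2$ raises the entropy of $f$ by at most $(\epsilon^3D+\log2)/\epsilon\le2\epsilon^2D$.

Draw $Y_0$ from $f$. Obtain $Y_1,Y_2,Y_3$ by resampling from $f$ within the cosets $H_0Y_0$, $Y_1H_1$, $Y_2H_2$ in turn. Each $Y_j$ has density $f$. With $\psi=\sqrt f$, Jensen's inequality gives
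$$\langle\psi,R_2R_1\mathcal L\psi\rangle\ge\E\Big[\frac{\psi(Y_3)}{\psi(Y_0)}\cdot\frac{\mathcal Lf}{f}(Y_1)\cdot\frac{R_1f}{f}(Y_2)\cdot\frac{R_2f}{f}(Y_3)\Big]\ge e^{-6\epsilon^2D},$$
since the expected logarithms of the last three factors are minus the three entropy increases.

On the other hand $\|\psi\|_2=1$, $\|\psi\|_1\le e^{-D'/2}$, and $R_1\mathcal L=R_1\mathcal LR_0$. Minkowski's inequality gives
$$\|(1-\Pi)\mathcal LR_0\psi\|_2\le\|\psi\|_1\max_AK^{1/2}.$$
With Proposition \ref{P4} we get
$$e^{-6\epsilon^2D}\le e^{-D'/2+C\epsilon D}+e^{-c\epsilon D}.$$
This is false for small $\epsilon_*$ and large $n$, which proves the claim.

Convolution and passage to a principal submatrix preserve upper bounds on densities. For $s\in[\ell,2\ell]$ we have $J^+\subset(s,s+n]$. So the law of $X^+$, restricted to $\mathcal E_s(t,D)$, has density at most $e^D$. The same applies to $X^-$. By Proposition \ref{P5} and the claim,
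$$\PP\big(\mathcal E^*,\ (\mu/U)(X)>e^{D'}\big)\le2\epsilon+2(\ell+1)e^{-D}.$$
Finally, restrict to $\mathcal E_0\cap\{(\mu/U)(X)\le e^{D'}\}$. There the product over $[-t/2-\epsilon n,t/2+\epsilon n]$ has density at most $e^{D'}$. Since $U\{f_{t+2\epsilon n}>e^{2D'}\}\le e^{-2D'}$, this case contributes at most $e^{-D'}$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(a)}
Fix $\delta<1/2$ and let $k=\km(1-\delta)$. By Theorem \ref{T1} and \eqref{count}, $k$ has order $n^2$. We have $P_t=\E\,Q^{*N_t}$, where $N_t$ is Poisson with mean $\rho t$. Here $\rho=n-1$ for the lazy coin and $\rho=(n-1)/2$ for the simple coin. With $t_0=(k+n^{3/2})/\rho$ it follows that $\|P_{t_0}-U\|_{TV}\le1-\delta+o(1)$.

Fix $\epsilon\le\epsilon_*$. Put $\epsilon_j=2^{-j}\epsilon$ and $t_{j+1}=t_j+2\epsilon_jn$. Define $D_j,\ell_j$ from $\epsilon_j$ by the formulas in \eqref{par}. Let $J$ be the first index with $\epsilon_J<n^{-1/19}$. Then
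$$t_J\le t_0+4\epsilon n,\qquad D_J\le n^{18/19}.$$

Call $s\in\mathbb Z$ \emph{bad} if $\mathcal E_s(t_0,D_0)$ fails, or if for some $j<J$ the translate by $s$ of the exceptional event of Proposition \ref{P6} for $(t_j,\epsilon_j)$ occurs. The bad set is stationary. By Propositions \ref{P2} and \ref{P6} it contains $0$ with probability $p\le6\epsilon+o(1)$. The maximal ergodic inequality says that, with probability at least $1-20p$, the proportion of bad integers in every interval $[0,s]$ and $[-s,0]$ is at most $1/10$.

On this event $0$ is good, and for each $j<J$ there are good integers $s_j^\pm\in\pm[\frac43\ell_j,\frac53\ell_j]$. We show by induction that $\mathcal E_s(t_j,D_j)$ holds for all good $s$ with $|s|\le2\ell_j$. This is clear for $j=0$. If $s$ is good and $|s|\le2\ell_{j+1}\le\ell_j/3$, then $s_j^\pm-s\in\pm[\ell_j,2\ell_j]$. So the translate of $\mathcal E^*$ occurs, and hence so does $\mathcal E_s(t_{j+1},D_{j+1})$. Thus
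$$P_{t_J}\{f_{t_J}>e^{D_J}\}\le C\epsilon.$$

The integers $k'\le k+5\epsilon n^2$ with $\PP\{N_{t_J}=k'\}\ge n^{-3}$ carry probability $1-o(1)$. So one of them has $Q^{*k'}\{f_{t_J}>e^{D_J}\}\le C\epsilon$. Off this set, $Q^{*k'}$ has density at most $n^3e^{D_J}$. By \eqref{gap},
$$d(k'+\lceil\epsilon n^2\rceil)\le C\epsilon+n^3e^{D_J-c\epsilon n}=C\epsilon+o(1).$$
Since $\epsilon$ is arbitrary, $\km(\delta)\le k+o(n^2)$. \qed

\section{Concentration and Entropy Bounds}\label{S5}

\subsection{Proof of Proposition \ref{P2}}
Define the rank of a matrix over $\Zm$ as the least number of terms $uw^T$ which sum to it. At most $m^{2ns}$ matrices have rank at most $s$.

A \emph{square} $S$ of side $2^h$ consists of $2^h$ consecutive clocks and a time interval of length $2^h$. Let $b(S)$ be $2^h$ plus the number of rings in $S$ of its first and last clocks. Deleting all rings in $S$ changes the product by a matrix of rank at most $b(S)$. To see this, first delete the rings of the two extreme clocks, each a change of rank at most one. The remaining factors from $S$ now commute with all other factors in that time interval, and their product differs from $I$ by rank at most $2^h$.

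Let $\mathcal C_h$ be the class of functions $\Psi$ of the rings and coins in a square $S$ of side $2^h$ which change by at most $b(S')$ when any dyadic subsquare $S'\subseteq S$ is emptied. Such a function satisfies
\begin{equation}\label{bd}
|\Psi-\E\Psi|\le b(S)+\E b(S).
\end{equation}
In particular $\E|\Psi-\E\Psi|^4\le C16^h$. Put $v_h=4^{-h}\sup_{\mathcal C_h}\operatorname{Var}\Psi$. We claim $v_h\to0$.

Given $\Psi\in\mathcal C_{h'}$ with $h'>h$, reveal the subsquares of side $2^h$ one at a time. Given the past, each martingale increment belongs to $\mathcal C_h$. Hence $v_{h'}\le v_h$.

Suppose $v_h\downarrow v>0$. Choose $\Psi\in\mathcal C_{2h}$ so that $Z_h=4^{-h}(\Psi-\E\Psi)$ has variance tending to $v$. The conditional variances of its $4^h$ increments have sum at most $v_h$, and the mean of this sum tends to $v$. So the sum tends to $v$ in probability. The fourth moments of the increments have sum $O(4^{-h})$. Under these two conditions the martingale central limit theorem \cite[Chapter 3]{HH} says that $Z_h$ converges in law to a normal variable of variance $v$. But \eqref{bd} gives $\PP\{|Z_h|\le7\}\to1$. This contradiction proves the claim.

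Now let $A=\{f_t>e^{\eta n^2}\}$, and suppose $P_t(A)$ is bounded below along a subsequence. Let $\Psi=\min_{Y\in A}\operatorname{rank}(X-Y)$. All relevant rings fit in a square of side $O(n)$, so $\operatorname{Var}\Psi=o(n^2)$. As $\Psi$ vanishes on $A$, it follows that $\Psi/n\to0$ in probability under $P_t$. However,
$$U\{\Psi\le\eta'n\}\le e^{-\eta n^2}m^{2\eta'n^2}\to0$$
for small $\eta'>0$. Thus $\|P_t-U\|_{TV}\to1$ along the subsequence, contrary to hypothesis. \qed

\subsection{Two Elementary Tools}
\begin{lemma}\label{L1}
Let $u_1,\dots,u_s$ generate an abelian group $E$ with $qE=0$, where $q\ge2$. If the $a_l$ are independent lazy coins, then $\sum a_lu_l$ takes no value with probability more than $|E|^{-1/\log_2q}$.
\end{lemma}
\begin{proof}
At least $\log_q|E|$ of the $u_l$ lie outside the group generated by their predecessors. Reveal the coins in decreasing order. At each such $l$, a prescribed sum confines $a_l$ to one residue class modulo an integer greater than $1$. This has probability at most $\frac12$.
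\end{proof}

The second tool is the variational inequality for relative entropy,
\begin{equation}\label{DV}
\E Z\le\KL(\PP\|\PP_0)+\log\E_0e^Z.
\end{equation}
Suppose $F$ counts occurrences among at most $n$ events. Suppose that under $\PP_0$, given some auxiliary variable, they are independent with probabilities at most $e^{-y}$. Taking $Z=yF/2$ gives
\begin{equation}\label{DV2}
\E F\le\frac2y\big(\KL(\PP\|\PP_0)+ne^{-y/2}\big).
\end{equation}

\subsection{Proof of Proposition \ref{P3}}
We construct a nearly uniform $h\in H$, nearly independent of $X_0\sim\mu$, such that $hX_0$ again has law $\mu$. Clock $i$ is a \emph{boundary} clock if $i$ and $i+1$ lie in different blocks, and is \emph{interior} otherwise.

\medskip\noindent\emph{Rounds.}
Let the current state $X$ have law $\mu$. In a \emph{round}, draw a fresh word $\tau$ of interior clocks and fresh coins $a$, with product $g\in H$. Then draw $(a',X')$ from the conditional law of $(a,X)$ given $(\tau,gX)$. The new state is $X'=g'^{-1}gX$, where $g'$ is the product for $(\tau,a')$, and it has law $\mu$. Call $g$ the forward half and $g'^{-1}$ the backward half.

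Let $\PP$ be the law of all words and coins in a sequence of rounds. Let $\PP_0$ be the law under which each $a'$ is fresh as well. The \emph{price} of a round is the conditional mutual information
$$I(a;gX\mid\tau)=\Ent(gX\mid\tau)-\Ent(\mu).$$
By the chain rule, the total price of consecutive rounds is the relative entropy, with respect to $\mu\otimes\PP_0$, of the joint law of their initial state and their words and coins.

In a round of \emph{scale} $x$, run all clocks for time $x$. Call a ring \emph{late} if it is at a boundary clock, or follows a late ring of the same or an adjacent clock. Let $\tau$ list the other rings. By commutation the full product is $g''g$, where $g''$ comes from the late rings and is independent of $gX$ given the ring times. So the price is at most $\Ent(P_x*\mu)-\Ent(\mu)\le\theta x$.

A \emph{run} of scale $x$ consists of $\lceil C_1\ell/x\rceil$ such rounds, and has price at most $C\ell\theta$. For each $x=2^jx_0\le\ell$, $j\ge0$, perform $\kappa=\lceil C_2\log(2\ell/x_0)\rceil$ runs. Let $h'$ be the product of all their halves.

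End with a \emph{final run}. Run the interior clocks for time $C_3\ell$, and treat each ring as a round of its own, with a coin uniform on $\{0,1\}$. The difference of two independent such coins is lazy. So the price of a ring of clock $i$ is at most $\Ent(x_i(a)X)-\Ent(\mu)$ with $a$ lazy. These quantities sum to at most $\theta$, as is seen by letting $x\to0$ above. The final run therefore also has price at most $C\ell\theta$. Let $h^*$ be its product, and put $h=h^*h'$.

The total price $\Lambda$ is at most $C\ell\theta\log^2(2\ell/x_0)$. It bounds both $I(X_0;h)$ and $\KL(\PP\|\PP_0)$. Since $hX_0$ has law $\mu$ and lies in the coset $HX_0$,
\begin{equation}\label{cost}
\begin{aligned}
\Ent(U_H*\mu)-\Ent(\mu)&=\log|H|-\Ent(hX_0\mid HX_0)\\
&\le\log|H|-\Ent(h\mid X_0)\\
&\le\log|H|-\Ent(h)+\Lambda.
\end{aligned}
\end{equation}

\medskip\noindent\emph{Failures.}
At scale $x$, the \emph{core} of a block is what remains after removing $\lceil8x\rceil$ indices from each end. For a prime $q\mid m$, the factors of a run act, through their principal submatrices, on vectors over $\mathbb F_q$ indexed by the core. A vector \emph{survives} as long as its first coordinate has always been zero. The run \emph{fails} in the block if, for some $q\mid m$, the vectors surviving the whole run form a space of dimension at least $\lceil c_1x\rceil$. The next lemma is proved in Section \ref{S5.4}.

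\begin{lemma}\label{L2}
For suitable $c_1,C_1$, the expected number under $\PP$ of blocks in which a given run of scale $x$ fails is at most $C\theta/x+n^{-3}$.
\end{lemma}

Under $\PP_0$, the blocks $h^*_B$ of $h^*$ are independent continuous time walks at time $C_3\ell$. Say that the final run fails in $B$ if the $\PP_0$-density of $h_B^*$ exceeds $2$ at the observed value. For large $C_3$, Theorem \ref{T3}, the bound \eqref{ab} and a Poisson tail bound show that this has $\PP_0$-probability at most $e^{-\ell}$. By \eqref{DV2}, the expected number of such blocks under $\PP$ is at most $C\theta+n^{-3}$.

\medskip\noindent\emph{The entropy of $h$.}
Work under $\PP_0$ and condition on the words. Row $i$ of $h'_B$ is the $i$th unit vector plus $\sum_la_lw_l$. Here the $a_l$ are the coins of the factors with index $i$, and $w_l$ is the current value of row $i+1$. The $w_l$ depend only on coins of larger index. Given those coins, Fourier inversion bounds the density of row $i$ by
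$$\Gamma_i=\sum_y\prod_l\varphi(w_l\cdot y),\qquad y\in(\Zm)^{B\cap(i,n]},$$
where $\varphi(z)=\cos^2(\pi z/m)$. Note that $1\le\Gamma_i\le m^{|B|}$. Put $\Gamma_B=\prod_{i\in B}\Gamma_i$. Integrating out the rows from the top down shows that the law of $h'_B$, weighted by $1/\Gamma_B$, has density at most $1$.

Suppose that none of the $\kappa$ runs of scale $x$ fails in $B$, and that $i,i+1$ lie in the core. Consider one of these runs, in the coordinates at its start. A vector supported on the part of the core beyond $i$ survives if it is orthogonal mod $q$ to all the $w_l$ of the run. So their common kernel mod $q$ has dimension at most $Cx$ for each prime $q\mid m$. Hence their common kernel mod $m$ has at most $m^{Cx}$ elements.

At most $\ell\log_2m$ of these $w_l$ generate the same group as all of them. H\"older's inequality over the $\kappa$ runs now gives, for large $C_2$,
$$\Gamma_i\le m^{Cx}\Big(\sum_{z\in\Zm}\varphi(z)^\kappa\Big)^{\ell\log_2m}\le e^{C'x}.$$
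There are only $O(x)$ other rows, so $\log\Gamma_B\le C|B|x$. Use the smallest scale without a failure, or the trivial bound if there is none. In all cases
\begin{equation}\label{Gam}
\log\Gamma_B\le C|B|x_0+C\ell\sum x,
\end{equation}
where the sum is over the scales of the runs which fail in $B$.

Let $W_B=\frac14\mathbf 1\{\text{the final run does not fail in }B\}+\frac1{2\Gamma_B}$. Under $\PP_0$ the blocks are independent given the words of $h'$. So the law of $h$, weighted by $\prod_BW_B$, has density at most $1$. Let $\phi$ be the density of $h$ under $\PP$, and apply \eqref{DV} with $e^Z=\phi(h)\prod_BW_B$. This gives
$$\log|H|-\Ent(h)\le\Lambda+L\log4+\E\sum_B\log\Gamma_B,$$
the sum being over blocks where the final run fails. By \eqref{Gam} and the two bounds on failures, the expectation is at most
$$Cx_0\min(n,\ell\theta)+C\ell\theta\log^2(2\ell/x_0)+C.$$
With \eqref{cost} this proves the proposition. \qed

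\subsection{Proof of Lemma \ref{L2}}\label{S5.4}
Fix $q$ and a block with nonempty core, and label the core $1,\dots,b$. The \emph{front} $F(y)$ of a nonzero vector is the index of its first nonzero coordinate. A subspace $Y$ has $\dim Y$ distinct fronts; let $\Phi(Y)$ be their sum. Put $s=\lceil c_1x\rceil$ and
$$\mathcal Z(V)=\sum_{Y\subseteq V,\ \dim Y=s}\lambda^{\Phi(Y)},$$
with $\lambda\in(1,2]$ chosen below. We follow $\mathcal Z(V)$, where $V$ is the space of current values of the surviving vectors. It falls sharply in a typical forward half, and under $\PP_0$ a backward half is very unlikely to restore it.

\medskip\noindent\emph{One vector.}
Run all core clocks, and let $y$ be a surviving nonzero vector. If $q$ is odd, $F$ falls by one at rate $\frac12$ and rises by one at rate at most $\frac14$. If $q=2$, put $u=y_{F+1}$ and $v=y_{F+2}$, regarded as integers $0$ or $1$ and taken to be $0$ outside the core. The drift of $F+u/3$ is
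$$\frac12\Big(-1+\frac{1-u}3+\frac{u(2+v)}3+\frac{v(1-2u)}3\Big)=-\frac{1+(1-u)(1-v)}6\le-\frac16.$$
In both cases the jumps and their total rate are bounded. So for $\lambda$ close to $1$ there is $c_0>0$ such that the product $g$ over time $x$ satisfies
\begin{equation}\label{one}
\E[\lambda^{F(gy)};\ y\text{ survives}]\le2e^{-c_0x}\lambda^{F(y)}.
\end{equation}

\medskip\noindent\emph{A forward half, under $\PP$.}
A late ring in the core requires time-ordered rings at $j=\lceil8x\rceil$ consecutive clocks leading in from an end of the block. This has probability at most $2x^j/j!\le e^{-x}$. Otherwise the forward half acts on the core as the full product does.

Let $y_1,y_2,\dots$ be a basis of $V$ with fronts $p_1>p_2>\cdots$. Exactly $(q-1)q^{j-1}$ vectors of $V$ have front $p_j$. Put $\zeta_j=(q-1)q^{j-1}\lambda^{p_j}$, and let $e_s$ be the $s$th elementary symmetric function. Counting bases with distinct fronts gives
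$$\mathcal Z(V)\le e_s(\zeta)\le q^{s^2}\mathcal Z(V).$$

Use primes for quantities after the forward half. By counting dimensions, some nonzero vector in the span of $y_j,y_{j+1},\dots$ survives and ends with front at least $p'_j$. Summing \eqref{one} over this span gives $\E\zeta_j'\le2qe^{-c_0x}\sum_{i\ge j}\zeta_i$ for the full product. So, except with probability $Cn^2e^{-cx}$,
$$\zeta_j'\le e^{-c_0x/2}\max_{i\ge j}\zeta_i\qquad\text{for all }j.$$

For $j_1<\dots<j_s$, let $i_l\ge j_l\ge l$ be the maximizing indices. They can be made distinct by lowering each $i_l$, in turn, by less than $l$. Since $\zeta_{i-1}\ge\zeta_i/q$, it follows that $\prod_l\zeta_{i_l}\le q^{s^2}e_s(\zeta)$. Hence
\begin{equation}\label{fw}
\mathcal Z(V')\le\big(nq^{2s}e^{-c_0x/2}\big)^s\mathcal Z(V).
\end{equation}

\medskip\noindent\emph{A backward half, under $\PP_0$.}
Let $g$ be the product along any fixed word with independent lazy coins. Fix a basis $y_1,\dots,y_s$ of a subspace $Y$, and indices $p_1,\dots,p_s$. We claim
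\begin{equation}\label{ret}
\PP_0\{F(gy_l)=p_l\text{ for all }l\}\le2^{\Phi(Y)-\sum p_l}.
\end{equation}

For $1\le p<b$, let $Y_p$ be spanned by the $y_l$ with $p_l>p$. Let $k_p$ be $\dim Y_p$ minus the number of fronts of $Y$ exceeding $p$. Then $\sum k_p=\sum p_l-\Phi(Y)$. Let $\sigma_j$ be the linear form on $Y_p$ giving coordinate $p+1$ just before the $j$th factor with index $p$. It depends only on coins of larger index.

On the event in \eqref{ret}, the first $p$ coordinates of $gy$ vanish for $y\in Y_p$. If all $\sigma_j(y)=0$, these coordinates evolve invertibly among themselves, so they vanished initially. Thus the $\sigma_j$ have rank at least $k_p$. Moreover the form $y\mapsto y(p)+\sum_ja_j\sigma_j(y)$ vanishes on $Y_p$. Given the rank condition, Lemma \ref{L1} bounds the chance of this by $2^{-k_p}$. Revealing the coins by decreasing $p$ proves \eqref{ret}.

A probability is at most $1$, so $2$ may be replaced by $\lambda$ in \eqref{ret}. Some basis of $Y$ has $\sum F(gy_l)=\Phi(gY)$. Summing over bases, over the $p_l$ and over $Y$ gives
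\begin{equation}\label{bw}
\E_0\,\mathcal Z(gV)\le(nq^s)^s\mathcal Z(V).
\end{equation}

\medskip\noindent\emph{Conclusion.}
For each backward half of the run, taking $V$ to $V'\subseteq gV$, form the ratio $\mathcal Z(V')/((nq^s)^s\mathcal Z(V))$, with $0/0=1$. Let $R_B$ be the product of these ratios in block $B$. Under $\PP_0$, given the words, the $R_B$ are independent, and by \eqref{bw} they have mean at most $1$. By \eqref{DV2} with $y=x\ell$, the expected number under $\PP$ of blocks with $R_B\ge e^{x\ell}$ is at most $C\theta/x+n^{-4}$.

Since $x\ge\log^2n$, the bound \eqref{fw} holds in all rounds and blocks, except with probability at most $n^{-5}$. Choose $c_1$ so that $n^2m^{3s}\le e^{c_0x/4}$. Initially $\mathcal Z\le(2q)^{\ell s}$, while a failure for $q$ leaves $\mathcal Z\ge1$. With \eqref{fw}, a failure therefore forces
$$R_B\ge(2q)^{-\ell s}e^{c_0C_1\ell s/4}\ge e^{x\ell}$$
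if $C_1$ is large. Summing over the primes $q\mid m$ completes the proof. \qed

\section{Eigenvalue Bounds}\label{S6}

\subsection{A Path Argument in Every Dimension}\label{S6.1}
\begin{proof}[Proof of Proposition \ref{P1}]
Put $\rho=|\xi|^{-1/s}$ and $\tau_j=\rho^{-j}/8$. Let $A_j$ be the set of $z$ for which $j$ is the first index with $|z_j|\ge\tau_j$. Since $|z_s|\ge\tau_s$, these sets partition $\Omega$. Write $\alpha_j=\sum_{A_j}f^2$ and $\mathcal D_j=\|f\circ T_j-f\|^2$. Clearly
$$\alpha_1\le64\rho^2\sum_z|z_1|^2f(z)^2.$$

For $j\ge2$ define a permutation $\pi_j$ of $\Omega$. It fixes $z$ if $|z_j|<\tau_j$. Otherwise $\pi_jz=T_{j-1}^bz$, where $b=\lceil2\tau_{j-1}/|z_j|\rceil\le3\rho$. The exponent depends only on $z_j$, so
$$\|f\circ\pi_j^{\pm1}-f\|^2\le9\rho^2\mathcal D_{j-1}.$$
Either $b=1$, or $b|z_j|<4\tau_{j-1}\le\frac12$. In both cases $|bz_j|\ge2\tau_{j-1}$. Hence $\pi_j$ maps $A_j$ into $A_{j-1}$. In particular $\alpha_2\le2\alpha_1+18\rho^2\mathcal D_1$.

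For $j\ge3$, both $\pi_{j-1}\pi_j$ and $\pi_j^{-1}\pi_{j-1}\pi_j$ map $A_j$ injectively into $A_{j-2}$. Their images are disjoint: $|z_{j-1}|\ge\tau_{j-1}$ on the first, while the second map restores $z_{j-1}$. Using $u^2\le\frac43v^2+4(u-v)^2$ along both maps gives
$$2\alpha_j\le\tfrac43\alpha_{j-2}+C\rho^2(\mathcal D_{j-1}+\mathcal D_{j-2}).$$
Summing over $j\ge3$ yields $\frac13\|f\|^2\le\alpha_1+\alpha_2+C\rho^2\sum_j\mathcal D_j$, and the proposition follows.
\end{proof}

\subsection{High Levels}
\begin{proof}[Proof of Proposition \ref{P4}]
Let $y_i$ be row $i$ of $M$, written as a column. Then $\chi_M(X)=e(\sum_i((X-I)y_i)_i)$, and so
$$\chi_M(Xg)=\chi_M(g)\,\chi_{M^g}(X),$$
where row $i$ of $M^g$ is $y_i'=gy_i$ restricted to $(i,n]$. The matrices $M$ and $M^g$ have the same new rows. Thus right multiplications preserve the range of $\Pi$, and we work on this range.

Let $R_{G_b}$ be the right average over $G_b$. Now $\|R_2R_1\|^2$ is the spectral radius of $R_1R_2$, which is the product of all the $R_{G_b}$ in some order. These commute unless their indices are adjacent. So any two orders are related by commutations and cyclic shifts, as in the proof that Coxeter elements are conjugate \cite[\S3.16]{Hum}. It therefore suffices to bound the spectral radius of $T=R_{G_0}R_{G_1}\cdots R_{G_L}$.

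For $i\in B_b$, let $w(i)$ be the part of $B_b\cup B_{b+1}$ beyond $i$. Let $c_{ip}$, $p\in w(i)$, be independent uniform entries of a matrix $\mathbf c$. A uniform element of $G_b$ is the increasing product over $i\in B_b$ of $I+\sum_pc_{ip}E_{ip}$, followed by a uniform matrix on $B_{b+1}$. The latter is absorbed by $G_{b+1}$. So $T$ averages over right multiplication by $g=(I-\mathbf c)^{-1}$. For any $y$, the vector $y'=gy$ is determined from the bottom up by
\begin{equation}\label{sweep}
y'(i)=y(i)+\sum_{p\in w(i)}c_{ip}\,y'(p).
\end{equation}

The coefficient of $\chi_{M'}$ in $T\chi_M$ is $\E[\chi_M(g);M^g=M']$. By \eqref{sweep}, the event $M^g=M'$ prescribes, for each $i$ separately, the sums $\sum_pc_{ip}M'_{i'p}$ for $i'<i$. On this event $\chi_M(g)=\prod_ie(\sum_pc_{ip}M'_{ip})$. So the coefficient vanishes unless
\begin{equation}\label{span}
y_i'|_{w(i)}\in\operatorname{span}\{y'_{i'}|_{w(i)}:i'<i\}\qquad\text{for every }i.
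\end{equation}
The spectral radius of $T$ is at most its largest absolute column sum. Hence it is at most the largest probability of \eqref{span}, over $M$ of level at least $r$.

Let $i_1<\dots<i_r$ be the first $r$ new rows. For $\alpha\in(\Zm)^r$ put $y'_\alpha=\sum_l\alpha_l\,gy_{i_l}$. Let $A_b$ be the group of $\alpha$ with $y'_\alpha=0$ on $B_b$. Let $A[i,b]$ be the group of $\alpha$ with $y'_\alpha=0$ on $(i,\max B_b]$. For $2\le b<L$, let $N_b$ be the greatest length of a sequence in $A_b$ no term of which lies in the group generated by $A_{b+1}$ and the earlier terms.

Condition on the rows of $\mathbf c$ below $B_b$. Fix a sequence $\alpha^1,\dots,\alpha^s$ with no term in the group generated by $A_{b+1}$ and the earlier terms. The restrictions of the $y'_{\alpha^j}$ to $B_{b+1}$ generate a group of order at least $2^s$. The row and column spans of a matrix over $\Zm$ have equal order. So by \eqref{sweep}, at each of the $\ell$ indices of $B_b$ in turn, these vectors all vanish with conditional probability at most $2^{-s}$. Thus $N_b\ge s$ has conditional probability at most $(m^r2^{-\ell})^s$. For $\epsilon_*$ small it follows that
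\begin{equation}\label{Nb}
\PP\Big\{\sum_bN_b\ge s\Big\}\le(Lm^r2^{-\ell})^s\le2^{-\ell s/2}.
\end{equation}

It remains to show that \eqref{span} forces $\sum N_b\ge r/\log_2m$. For each $b$, go through the increasing subgroups $A[i,b]\subseteq A_b$, $i<\min B_b$. In each, add elements greedily until those chosen generate it modulo $A_{b+1}$. At most $N_b$ elements are chosen. Let $Z$ be generated by all the elements chosen, for all $b$. Then $|Z|\le m^{\sum N_b}$, and $A[i,b]\subseteq Z+A[i,b+1]$. Iterating,
$$A[i,b]\subseteq Z+A[i,L]\qquad(i<\min B_b).$$

By \eqref{span}, for each $l\le r$ there is a vector $\alpha^l$, with $l$th coordinate $1$ and later coordinates $0$, such that $y'_{\alpha^l}$ vanishes on $w(i_l)$. So $\alpha^l\equiv z_l$ modulo $A[i_l,L]$ for some $z_l\in Z$. Suppose $z_l$ were a combination of $z_1,\dots,z_{l-1}$. The groups $A[i,L]$ increase with $i$, so $\alpha^l$ would be a combination of $\alpha^1,\dots,\alpha^{l-1}$ modulo $A[i_l,L]$. This is impossible because row $i_l$ is new. Hence $|Z|\ge2^r$, and \eqref{Nb} finishes the proof.
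\end{proof}

\subsection{Low Levels}
\begin{proof}[Proof of Proposition \ref{P5}]
A matrix of level less than $r$ can be written $M_{ij}=W_i\cdot Y_j$ for $i<j$, where $W,Y$ are $n\times r$ matrices with rows $W_i,Y_j$. Then $\chi_M(X)$ is a constant phase times $e(\operatorname{tr}W^TXY)$.

Let $\bar S_p$ be the span of the $Y_j$ with $j>p$, and $S_p$ the span of those in the same block as $p$. Define $\bar T_p$ and $T_p$ likewise from the $W_i$ with $i<p$. The orbits
$$\mathcal Y=H_0Y=\prod_p(Y_p+S_p),\qquad\mathcal W=H_0^TW=\prod_p(W_p+T_p)$$
determine these groups. Call $(\mathcal W,\mathcal Y)$ a \emph{pattern}. A chain of subgroups of $(\Zm)^r$ has at most $r\log_2m$ strict inclusions. So each orbit has a member with at most $r\log_2m$ nonzero rows per block. The number $\mathcal N$ of patterns therefore satisfies
$$\log\mathcal N\le CLr(r+\log n)\le C\epsilon^7D.$$

\medskip\noindent\emph{Separating rows from columns.}
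For $Y$ and $W$ uniform on their orbits, put
\begin{align*}
\alpha(X)&=\PP\{(XY)_p\perp T_p\text{ for all }p>2\ell\},\\
\beta(X)&=\PP\{(X^TW)_p\perp S_p\text{ for all }p\le n-2\ell\}.
\end{align*}
For $M$ arising from the pattern, $|\mathcal LR_0\chi_M(X)|=|\E\,e(\operatorname{tr}W^TXY)|$. Averaging first over $W$ bounds this by $\alpha(X)$. Averaging first over $Y$ bounds it by $\beta(X)$.

The matrix $M$ depends on $W_p$ only modulo $\bar S_p^\perp$, and on $Y_p$ only modulo $\bar T_p^\perp$. So the pattern gives at most
$$\prod_p[T_p:T_p\cap\bar S_p^\perp]\cdot\prod_p[S_p:S_p\cap\bar T_p^\perp]$$
matrices $M$. For uniform $X$ and fixed $Y$, the $(XY)_p$ are independent and uniform on cosets of $\bar S_p$. So the uniform mean of $\alpha$ satisfies
$$U(\alpha)\le\prod_{p>2\ell}[T_p:T_p\cap\bar S_p^\perp]^{-1},$$
and similarly for $\beta$. Put $\tilde\alpha=\alpha/U(\alpha)$ and $\tilde\beta=\beta/U(\beta)$, omitting patterns for which a mean is zero. Then
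\begin{equation}\label{Kb}
K(X)\le m^{4\ell r}\sum_{\text{patterns}}\tilde\alpha(X)\tilde\beta(X).
\end{equation}

\medskip\noindent\emph{A product formula.}
Let $v_j=(X_{pj})_{2\ell<p<j}$. Let $\alpha_j$ be the conditional mean of $\alpha$ under $U$, given the $v_i$ with $i\le j$. Up to a constant factor, $\alpha_j$ is the number of $Y\in\mathcal Y$ with
$$Y_p+\sum_{p<i\le j}X_{pi}Y_i\in T_p^\perp+\bar S_{\max(p,j)}\qquad\text{for all }p>2\ell.$$
On $\mathcal Y$, the row $Y_j$ is constant modulo $\bar S_j$. So, given the earlier columns, these conditions are jointly affine in $(Y,v_j)$. Hence $\alpha_j$, as a function of $v_j$, is a multiple of the indicator of a coset $\mathcal A_j$ determined by the earlier columns. (If $\alpha_{j-1}=0$, take $\mathcal A_j$ to be everything.)

Let $\Omega_j$ be the quotient by the subgroup of which $\mathcal A_j$ is a coset. Since $\alpha_j$ has conditional mean $\alpha_{j-1}$,
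\begin{equation}\label{prod}
\tilde\alpha(X)=\prod_{2\ell<j\le n}|\Omega_j|\,\mathbf 1\{v_j\in\mathcal A_j\}.
\end{equation}
The $j$th factor is $1$ if $Y_j\in\bar S_j$. This leaves at most $r\log_2m$ indices $j$, determined by the pattern.

\medskip\noindent\emph{The set $\mathcal B^+$.}
Put $\kappa=\ell/(2n\log_2m)$ and $\Delta=12D/\ell+4$. A matrix on $J^+$ belongs to $\mathcal B^+$ if, for some pattern and some $j\le n$ with $|\Omega_j|\ge e^\Delta$, the columns $j+1,\dots,j+\ell$, restricted to $(2\ell,j)$, generate a subgroup of $\Omega_j$ of order less than $|\Omega_j|^\kappa$.

Such a subgroup is generated by at most $\kappa\log_2|\Omega_j|\le\ell/2$ of these columns. Under the uniform law, given the columns before $j$, the images of the $\ell$ columns in $\Omega_j$ are independent and uniform. Since $\kappa\le\frac12$, the uniform measure of $\mathcal B^+$ is at most
$$n\,\mathcal N\,2^\ell e^{-\Delta\ell/4}\le e^{-2D}.$$

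\medskip\noindent\emph{The walk.}
For the product over a time interval, $v_j=\sum_la_lu_l$. Here the $a_l$ are the coins of clock $j-1$, and $u_l$ is the image of the $(j-1)$st unit vector under the subsequent rings of the clocks $i<j-1$. Every later column, restricted to $(2\ell,j)$, is also a linear combination of the $u_l$.

So $X^+\notin\mathcal B^+$ implies the following event $\mathcal G_j$: either $|\Omega_j|<e^\Delta$, or the $u_l$ generate a subgroup of $\Omega_j$ of order at least $|\Omega_j|^\kappa$. Condition on the clocks $i<j-1$ with their coins, and on the ring times of clock $j-1$. This determines $\mathcal G_j$, $\mathcal A_j$ and the earlier factors of \eqref{prod}. With $\sigma=\kappa/\log_2m$, Lemma \ref{L1} shows that on $\mathcal G_j$ the conditional probability of $v_j\in\mathcal A_j$ is at most $(e^\Delta/|\Omega_j|)^\sigma$. Therefore
$$\E[\tilde\alpha(X)^\sigma;\ X^+\notin\mathcal B^+]\le e^{\sigma\Delta r\log_2m}.$$

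Apply Markov's inequality and sum over patterns. Except on an event of probability $\epsilon/2$, if $X^+\notin\mathcal B^+$ then every pattern has
$$\log\tilde\alpha(X)\le\Delta r\log_2m+\sigma^{-1}\log(2\mathcal N/\epsilon)\le C\epsilon^2D.$$
Reflection in the antidiagonal reverses the order of the clocks and of time, so it preserves the law of the walk. It exchanges the roles of $\alpha$ and $\beta$, and of $J^+$ and $J^-$. The same argument, for the reflected partition, gives $\mathcal B^-$ and the same bound for $\tilde\beta$. Now \eqref{Kb} gives $K(X)\le e^{C\epsilon D}$.
\end{proof}

\end{document}
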